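\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mypar}[1]{\smallskip\noindent{\sc #1.}}
\newcommand{\proc}[2]{\begin{center}\fbox{\begin{minipage}{.94\linewidth}\centerline{\bf #1}\smallskip #2\end{minipage}}\end{center}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\Val}{Val}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\extg}{G^{\sf ext}}
\newcommand{\intg}{G^{\sf int}}
\newcommand{\qadv}{\hat{\mathcal A}}
\newcommand{\red}{\mathcal R}
\newcommand{\expt}{\mathcal D}
\newcommand{\avg}{\mathcal N}
\newcommand{\regS}{{\sf S}}
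\newcommand{\regX}{{\sf X}}
\newcommand{\Sample}{{\sf Sample}}
\newcommand{\tO}{\widetilde O}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\lmax}{\lambda_{\max}}

\title{A Note on Lifting Adaptive Reductions\\ with One Copy of Quantum Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical security reduction may run its adversary many times. A quantum adversary may depend on a state that cannot be copied and that one run destroys. Song (2014) showed that straight-line reductions carry over to quantum adversaries. Bitansky, Brakerski and Kalai (2022) lifted reductions with many calls, using one copy of the adversary's state. They require classical, \emph{non-adaptive} calls and a non-interactive game with a polynomial solution space.

We lift \emph{every} black-box reduction from a game with polynomially many winning answers per choice of the challenger's coins. The reduction may be adaptive, may rewind, and may query in superposition. The game may be interactive, and its winning answers need not be publicly recognizable. The lifted reduction runs in polynomial time, uses one copy of the state, and returns a state that is almost as useful. For games with any number of winning answers, we lift reductions that adaptively probe the adversary before one straight-line run.

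Both results come from a simulation theorem: one copy of a state suffices to answer a given algorithm's adaptive queries for expectation values, consistently with a fixed surrogate state of almost the same quality. We apply the results to pseudorandom generators, concurrent attacks, and Regev's reduction for lattice problems.
\end{abstract}

\section{Introduction}

Replacing factoring by a quantum-resistant assumption does not by itself make a scheme quantum-secure. The reduction from the assumption must also accept a quantum attacker. Song~\cite{Son14} proposed to settle this for whole classes of proofs by \emph{lifting theorems}, and gave a criterion that is easy to check. A black-box reduction lifts if it runs the adversary in a straight line and its success depends only on the adversary's success probability.

Many proofs are not of this form. They call the adversary repeatedly and choose each call in the light of earlier answers. Suppose that the attacker holds a quantum state $\rho$, its \emph{advice}, obtained for instance in an earlier protocol. The first call may ruin $\rho$. For non-interactive games the usual remedy is to hand the reduction many copies of $\rho$. This shows that an attack on the assumption exists, but it does not build one from the attacker we were given.

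Bitansky, Brakerski and Kalai~\cite{BBK22} therefore asked for \emph{constructive} reductions, which use one copy, and \emph{durable} ones, which can be run again. To our knowledge theirs is the strongest general lifting theorem of this kind. It covers non-interactive games in which each instance has a polynomial-size, efficiently recognizable set of candidate solutions. They also show, assuming post-quantum obfuscation, that the bound on the number of solutions cannot simply be dropped.

Their theorem needs the reduction to be non-adaptive. State repair~\cite{CMSZ21} maintains the adversary's overall success probability, but the set of questions that it answers correctly can move after every call. The remedy in~\cite{BBK22} is to shuffle the real queries among dummy ones, which requires knowing all of them in advance.

\mypar{Contributions} We remove the restriction to non-adaptive reductions, along with several others. Call a game \emph{sparse} if, on average over the challenger's coins, only polynomially many answer sequences win. Our main result, Theorem~\ref{thm:sparse}, is the following.

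\begin{quote}
\emph{Every black-box reduction that uses an adversary for a sparse game lifts to a polynomial-time quantum reduction that uses one copy of the advice. The effectiveness of the reduction and the quality of the advice are preserved up to any inverse-polynomial error.}
\end{quote}

A second result, Theorem~\ref{thm:probe}, applies to games that are not sparse. It extends the straight-line criterion by letting the reduction first run any number of adaptively chosen one-bit experiments on the adversary. Table~\ref{tab:compare} compares the results.

\begin{table}[ht]
\caption{General lifting theorems that use one copy of the adversary's state.}
\label{tab:compare}
\begin{center}\small
\begin{tabular}{|l|p{5.6cm}|p{6cm}|}
\hline
 & Calls to the adversary & Adversary's game\\ \hline
\cite{Son14} & one straight-line run & any\\ \hline
\cite{BBK22} & many; classical and non-adaptive & non-interactive; few recognizable solutions\\ \hline
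Theorem~\ref{thm:sparse} & many; adaptive, rewinding, in superposition & interactive; few winning answers, possibly private\\ \hline
Theorem~\ref{thm:probe} & adaptive one-bit probes, then one straight-line run & any efficient classical game\\ \hline
\end{tabular}
\end{center}
\end{table}

The common tool is Theorem~\ref{thm:sim}. One copy of $\rho$ cannot reveal the probabilities $\Tr(\rho O_x)$ with which $\rho$ passes various tests $O_x$. But a reduction would be equally well served by the probabilities $\Tr(\sigma O_x)$ for any good state $\sigma$, provided that $\sigma$ is fixed before the real challenge arrives. We show how to supply these.

To do so, we answer queries using the observables $O_x$ averaged over the time evolution of a Hamiltonian $K$. Such queries almost conserve the energy. Initially $K$ is a large multiple of the operator that describes the adversary's success. We then rehearse the reduction many times, each time adding a queried observable to $K$ with a \emph{random sign}. Whenever later queries disturb an earlier answer, we can turn the disturbance into a gain in energy. After $N$ rounds on $s$ qubits the random terms can account for only $O(\sqrt{Ns})$ energy, so most rounds have little disturbance. An online learning argument then shows that undisturbed answers are predicted by a single state $\sigma$.

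\mypar{Remarks} As in other forms of quantum rewinding, the lifted reduction runs the adversary's circuit and its inverse. It also uses the code of both challengers, though never the real challenger's secrets. The state $\sigma$ occurs only in the analysis and is never computed. Our polynomials are large, and we make no claim about concrete security.

\mypar{Other Related Works} Buxbaum and Mahmoody~\cite{BM25} lift black-box reductions for two-message games when there is no one-copy requirement. Tomer and Zhandry~\cite{TZ25} simulate superposition access to a sampled oracle from polynomially many copies of an advice state. Chan, Freitag and Pass~\cite{CFP22} study reductions relative to general stateful oracles. Zhandry~\cite{Zha20,Zha23} handles particular patterns of adaptive queries to a quantum decoder in traitor tracing. For general interactive games, rewinding reductions can fail to lift even without advice~\cite{LMQW22}. Lifting in the random-oracle model~\cite{YZ21} is a separate question.

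Several ingredients are borrowed. Estimating a success probability while preserving it comes from~\cite{MW05,Zha20,CMSZ21}. Dummy executions and the use of the bound on the advice length appear in~\cite{BBK22}. Using a Hamiltonian to read expectation values from one copy goes back to protective measurement~\cite{AV93} and ground-state tomography~\cite{FGH10}, which rely on a spectral gap. A version for metastable states relies on decay of correlations~\cite{Che26}. We assume neither. The random perturbation is in the spirit of stochastic localization~\cite{Eld13}, and the learner is matrix multiplicative weights~\cite{AK07,ACH18}. The new step is the conversion of disturbance into energy, and its use to produce a surrogate state.

\section{Preliminary}

\mypar{Basic notations} The security parameter is $n$. We write $\|\cdot\|$ for the operator norm and the Euclidean norm, and $Y$ for the Pauli matrix. For real random variables we write $v'\succeq_\delta v$ if
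\[
\E f(v')\ \ge\ \E f(v-\delta)-\delta\qquad\text{for every nondecreasing } f:\mathbb R\to[0,1].
\]
This holds if some coupling has $v'\ge v-\delta$ except with probability $\delta$. Errors add when the relation is chained.

\mypar{Machine Models} A quantum adversary $\qadv$ consists of polynomial-size interactive circuits and an advice state $\rho$ in an $s$-qubit register $\regS$, where $s\ge1$. A \emph{test} is a polynomial-size circuit that takes $\regS$, uses fresh ancillas, and outputs one bit. We identify it with the operator $0\le O\le I$ for which it accepts $\rho$ with probability $\Tr(\rho O)$. A \emph{family of tests} $\{O_x\}$ is given by one circuit with an additional classical input $x$, the \emph{label}.

\mypar{Weak measurements} For Hermitian $A$, let $\Rot(A)=\exp(-iA\otimes Y/2)$, where $Y$ acts on a target qubit. To \emph{weakly measure} $A$, apply $\Rot(A)$ with the target in state $|+\rangle$ and measure the target. Report $y=1$ on $|1\rangle$ and $y=-1$ on $|0\rangle$. The Kraus operators are
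\begin{equation}\label{eq:weak}
M_y=\frac{\cos(A/2)+y\sin(A/2)}{\sqrt2},\qquad\text{so}\qquad M_y^2=\frac{I+y\sin A}{2}.
\end{equation}
On an eigenvector with eigenvalue $p\in[0,1]$, repeated outcomes are independent with mean $\sin p$. The derivative of $\sin$ exceeds $1/2$ on $[0,1]$. By Hoeffding's inequality, $O(\eps^{-2}\log(1/\zeta))$ repetitions therefore give an estimate in $[0,1]$ that is within $\eps$ of $p$ except with probability $\zeta$.

\mypar{Standard tools} For Hermitian $K,A$, unitaries $U,V$ and a state $\varphi$, we have
\begin{equation}\label{eq:comm}
\begin{gathered}
\|[K,e^{iA}]\|\le\|[K,A]\|,\qquad \|[K,UV]\|\le\|[K,U]\|+\|[K,V]\|,\\
|\Tr(KU\varphi U^\dagger)-\Tr(K\varphi)|\le\|[K,U]\|.
\end{gathered}
\end{equation}
The next lemma is also standard~\cite{AW02,AK07}. Appendix~\ref{apx:matrix} proves it with these constants.

\begin{lemma}\label{lem:matrix}
Let $O_1,O_2,\dots$ be operators on $s$ qubits with $0\le O_j\le I$.
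\begin{enumerate}
\item[(a)] Suppose each $e_j$ is a uniform sign independent of $O_1,e_1,\dots,O_{j-1},e_{j-1},O_j$. Then $\E\,\lmax(\sum_{j\le t}e_jO_j)\le\sqrt{2ts}$.
\item[(b)] Let $L\ge s$, $\theta=\frac12\sqrt{s/L}$ and $c_1,\dots,c_L\in[-2,2]$. Let $\sigma_j$ be the state proportional to $\exp(\theta\sum_{l<j}c_lO_l)$. Then every state $\chi$ satisfies
\[
\sum_{j=1}^L c_j\big(\Tr(\chi O_j)-\Tr(\sigma_jO_j)\big)\le4\sqrt{sL}.
\]
\end{enumerate}
\end{lemma}

\begin{fact}\label{fact:ro}
Consider an algorithm, of any running time, that makes $Q$ quantum queries to a uniformly random function $\Theta$.
\begin{enumerate}
\item[(a)] Its output distribution is unchanged if $\Theta$ is only $2Q$-wise independent~\cite{Zha12}.
\item[(b)] Fix for each input $z$ a set $B_z$ containing at most a fraction $\mu$ of the range. The algorithm outputs $z$ with $\Theta(z)\in B_z$ with probability at most $(2Q+1)^2\mu$~\cite{DFM20,YZ21}.
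\end{enumerate}
\end{fact}

\section{Defining Games, Reductions and Liftings}

We use the vocabulary of~\cite{Son14}. A game $G$ is played between a challenger and an adversary $\mathcal A$, and $\omega_G(\mathcal A)$ is the probability that the challenger outputs {\sf succ}. A reduction $\red=(\extg,T,\intg)$ turns an adversary for the internal game $\intg$ into one for the external game $\extg$. All interactions follow a schedule that depends only on $n$.

The internal challenger is a classical polynomial-time machine. The external challenger is a classical or quantum polynomial-time machine. Except in Section~\ref{sec:probe}, its verdict may be an arbitrary, even inefficient, function of its final measured state.

We split the adversary's messages in $\intg$ into $m$ bits. In step $i\le m$ the challenger sends a string $a_i$, possibly empty, and the adversary returns a bit $b_i$. The challenger's coins $r$ and the string $b\in\{0,1\}^m$ determine the transcript. Let ${\rm Win}(r)$ be the set of strings $b$ that lead to {\sf succ}.

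\begin{definition}[Sparse games]
The game $\intg$ is \emph{$k$-sparse} if $\E_r|{\rm Win}(r)|\le k$. It is \emph{sparse} if this holds for a polynomial $k\ge1$.
\end{definition}

Non-interactive decision games are $1$-sparse. So is recovering a random plaintext from its encryption, although a candidate plaintext may be impossible to check without the challenger's coins. An interactive game is sparse if the adversary sends $O(\log n)$ bits in total, or if each of its messages has only one acceptable value given the coins and the history.

A \emph{classical adversary} is a function $b=F(u,a_1,\dots,a_m)$ with a random tape $u\in\{0,1\}^n$, where $b_i$ depends only on $u$ and $a_{\le i}$. It need not be efficient. The reduction is \emph{black-box} if $T$ is a classical or quantum polynomial-time machine with oracle access to $F$. Thus $T$ can choose tapes and rewind, and a quantum $T$ can query in superposition.

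Let $\beta:[0,1]\to[0,1]$ be nondecreasing, possibly depending on $n$, and put $\beta(v)=\beta(0)$ for $v<0$. The reduction is \emph{$\beta$-effective} if
\[
\omega_{\extg}(T^F)\ge\beta(\omega_{\intg}(F))\qquad\text{for every }F.
\]

For a quantum adversary $\qadv$, playing $\intg$ against its circuits is a test, which we call $H$. Let $\Val(\rho)$ be the random eigenvalue obtained by measuring the observable $H$ on $\rho$. Then
\[
\E\Val(\rho)=\Tr(\rho H)=\omega_{\intg}(\qadv).
\]

\begin{definition}[One-copy liftings]\label{def:lift}
A $\beta$-effective reduction has a \emph{one-copy lifting} if there is a quantum machine $\hat T$ as follows. It receives the circuits of $\qadv$, one copy of $\rho$, and an inverse polynomial $\delta$. It runs in time polynomial in $n$, $1/\delta$ and the size of $\qadv$. For all large $n$ and every $\rho$,
\begin{equation}\label{eq:lift}
\omega_{\extg}(\hat T(\qadv))\ \ge\ \E\,\beta(\Val(\rho)-\delta)-\delta .
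\end{equation}
The lifting is \emph{durable} if $\hat T$ also returns an $s$-qubit state $\rho_{\rm out}$ with $\Val(\rho_{\rm out})\succeq_\delta\Val(\rho)$.
\end{definition}

\mypar{Properties of a lifting}
\begin{itemize}
\item For convex $\beta$, the right side of~\eqref{eq:lift} is at least $\beta(\omega_{\intg}(\qadv)-\delta)-\delta$. In general the expectation is needed, since $\rho$ may be a mixture of perfect and useless advice~\cite{BBK22}. For threshold functions $\beta$ we use that, for $c\ge0$,
\begin{equation}\label{eq:markov}
\omega_{\intg}(\qadv)\ge c+\eps\quad\Longrightarrow\quad\Pr[\Val(\rho)\ge c+\eps/2]\ge\eps/2 .
\end{equation}
\item Suppose $\extg$ has a trivial strategy of value $c'$, such as guessing a bit. Before lifting, let $T$ estimate $\omega_{\intg}(F)$ and use that strategy when the estimate is too low. Then $\beta$ is everywhere at least $c'$, up to a negligible term. So~\eqref{eq:lift} also preserves a noticeable \emph{advantage} over $c'$.
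\item A durable lifting can be run again on its output state. With accuracy $\delta/(2i^2)$ in the $i$th run, the total loss in the advice is at most $\delta$. The polynomial number of runs need not be known in advance.
\end{itemize}

\section{Quantum-Friendly Reductions with One Copy}

We first prove the simulation theorem, which does not mention games. The two lifting theorems follow from it.

\subsection{Simulating an Expectation Oracle}

Fix a family of tests $\{O_x\}$. The \emph{expectation oracle} of a state $\sigma$ is the unitary
\[
E_\sigma=\Rot\Big(\sum_x\Tr(\sigma O_x)\proj x\Big)
\]
on a label register $\regX$ and a target qubit. Repeated calls to it estimate $\Tr(\sigma O_x)$.

An \emph{experiment} $\expt$ of length $q\ge1$ is a list of unitary circuits $V_1,\dots,V_q$ on a workspace that contains $\regX$ and the target qubit. Its \emph{ideal execution with $\sigma$} prepares
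\[
V_qE_\sigma V_{q-1}\cdots E_\sigma V_1|0\rangle
\]
and measures the workspace, obtaining a string $w$. It then runs the test $O_x$ on a copy of $\sigma$, where $x$ is the $\regX$-part of $w$, and obtains a bit $o$. The output is $(w,o)$.

A \emph{simulator} is given the circuits of $\expt$ and of the tests, and the register $\regS$. It first runs a preparation phase, which leaves a classical record $R$. The \emph{real execution} then starts $\expt$ on a fresh workspace. The simulator serves each oracle call by acting only on $\regX$, the target qubit and its own registers. After the last call it \emph{releases} $\regS$, and the final test is run on this register. We write $\rho_{\rm out}$ for the released state, before that test.

\begin{theorem}[One-copy simulation]\label{thm:sim}
There is a simulator with the following property. Given a test $H$, a family $\{O_x\}$, an experiment $\expt$ and $\delta\in(0,1)$, it runs in time polynomial in their sizes and $1/\delta$. Each record $R$ determines a state $\sigma_R$, and for every initial state $\rho$ of $\regS$:
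\begin{enumerate}
\item[(i)] on average over $R$, the output of the real execution given $R$ is within statistical distance $\delta$ of the output of the ideal execution with $\sigma_R$;
\item[(ii)] $\Tr(\sigma_RH)\succeq_\delta\Val(\rho)$;
\item[(iii)] $\Val(\rho_{\rm out})\succeq_\delta\Val(\rho)$.
\end{enumerate}
\end{theorem}

Most of the work goes into a version that preserves only the mean.

\begin{proposition}\label{prop:mean}
Theorem~\ref{thm:sim} holds with (ii) and (iii) replaced by
\[
\E\Tr(\sigma_RH)\ge\Tr(\rho H)-\delta\qquad\text{and}\qquad\Tr(\rho_{\rm out}H)\ge\Tr(\rho H)-\delta .
\]
\end{proposition}

\mypar{The construction} Add a label $\star$ with $O_\star=H$, and set
\[
\nu=\frac{\delta^2}{4(q+1)^2},\quad
L=\Big\lceil\frac{256s}{\nu^2}\Big\rceil,\quad
N=\Big\lceil s\Big(\frac{2304}{\delta\nu^2}\Big)^2\Big\rceil,\quad
B=\frac{6\sqrt{Ns}}{\delta},\quad \tau=2qLN .
\]
For a Hermitian operator $K$ on $\regS$, define
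\[
\avg_K(\chi)=\frac1\tau\int_0^\tau e^{-iKt}\chi e^{iKt}\,dt,\qquad
\tO_x=\frac1\tau\int_0^\tau e^{iKt}O_xe^{-iKt}\,dt,\qquad
\Gamma_K=\Rot\Big(\sum_x\proj x\otimes\tO_x\Big).
\]
The operator $K$ behind $\tO_x$ will be clear from the context. We have $0\le\tO_x\le I$ and $\Tr(\avg_K(\chi)O_x)=\Tr(\chi\tO_x)$, and $\avg_K$ preserves the expectation of $K$. Integrating a derivative gives $i\tau[K,\tO_x]=e^{iK\tau}O_xe^{-iK\tau}-O_x$. Hence
\begin{equation}\label{eq:slow}
\|[K,\tO_x]\|\le\frac1\tau,\qquad\|[K,\Gamma_K]\|\le\frac1{2\tau}.
\end{equation}
The second bound also holds for a controlled $\Gamma_K$.

We describe and analyze the simulator with exact gates. Appendix~\ref{apx:eff} implements them in polynomial time. The basic subroutine samples a query of $\expt$ together with a noisy answer.

\proc{Procedure $\Sample(K)$}{
\begin{enumerate}
\item Choose $i\in\{0,\dots,q\}$ uniformly. If $i=0$, set $x=\star$. Otherwise apply $V_i\Gamma_KV_{i-1}\cdots\Gamma_KV_1$ to $\regS$ and a fresh workspace, measure $\regX$ to get $x$, and discard the workspace.
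\item Weakly measure $\tO_x$ on $\regS$ to get $y$. Output $(x,y)$.
\end{enumerate}}

A run touches $\regS$ only through at most $q$ applications of $\Gamma_K$, counting the one in step~2. Training starts from $K_0=BH$.

\proc{Training round $t$, with $K=K_{t-1}$}{
\begin{enumerate}
\item Choose $j\in\{1,\dots,L\}$ uniformly and run $\Sample(K)$ $j$ times. Let $x$ be the last label.
\item Let $U$ be the unitary, on $\regS$ and fresh ancillas, that performs $L-j$ more runs of $\Sample(K)$ with all measurements deferred. Without applying $U$, weakly measure
\[
\Delta=U^\dagger\tO_xU-\tO_x
\]
on $\regS$ and these ancillas. Call the outcome $z$.
\item Draw a uniform sign $e$. If $e=z$, apply $U$. Discard the ancillas.
\item Apply $\avg_K$ to $\regS$, and set $K_t=K+eO_x$.
\end{enumerate}}

\proc{The simulator}{
\begin{itemize}
\item \emph{Preparation.} Choose $t^*\in\{0,\dots,N-1\}$ and $j^*\in\{0,\dots,L-1\}$ uniformly. Run $t^*$ training rounds, put $K=K_{t^*}$, and run $\Sample(K)$ $j^*$ times. The record $R$ lists all indices, labels, signs and outcomes.
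\item \emph{Queries.} Serve each oracle call with $\Gamma_K$.
\item \emph{Release.} Apply $\avg_K$ to $\regS$ and hand it over.
\end{itemize}}

\mypar{Disturbance yields energy} Let $\rho_t$ be the state of $\regS$ after round $t$, conditioned on the record so far, and let $\mathcal E_t=\E\Tr(\rho_tK_t)$. Let $\xi$ be the conditional state of $\regS$ and the fresh ancillas just before the measurement in step~2. Put $D_t=\E\Tr(\xi\Delta^2)$. This measures how much the later samples would disturb the answer to $x$.

\begin{lemma}\label{lem:energy}
For $1\le t\le N$ we have $\mathcal E_t\ge\mathcal E_{t-1}+D_t/4-1/N$. Moreover $D:=\frac1N\sum_{t=1}^ND_t\le\nu^2/64$.
\end{lemma}

\begin{proof}
We first bound the change in the expectation of $K=K_{t-1}$. Operations outside $\regS$ do not change it, on average over their outcomes, and neither does $\avg_K$. Steps~1 and~3 together use at most $qL$ possibly controlled gates $\Gamma_K$. By~\eqref{eq:comm} and~\eqref{eq:slow}, they change it by at most $qL/(2\tau)$. Also
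\[
\|[K,\Delta]\|\le2\|[K,U]\|+2\|[K,\tO_x]\|\le(qL+2)/\tau\le3qL/\tau,
\]
so step~2 changes it by at most $3qL/(2\tau)$. The total is at most $2qL/\tau=1/N$.

Next consider the new term $eO_x$. Condition on the record up to the end of step~1, and let $C=(U^\dagger\tO_xU+\tO_x)/2$. Pulled back through steps~4 and~3, the observable $O_x$ becomes $U^\dagger\tO_xU$ if $e=z$, and $\tO_x$ otherwise. In both cases this equals $C+ez\Delta/2$. The Kraus operators $M_z$ of step~2 do not depend on $e$, so the contribution of $C$ cancels when we average over $e$. By~\eqref{eq:weak},
\begin{align*}
\E\big[e\Tr(\rho_tO_x)\big]
&=\E_e\sum_z e\,\Tr\big(\xi M_z(C+ez\Delta/2)M_z\big)\\
&=\tfrac12\sum_z z\Tr(\xi M_z\Delta M_z)
=\tfrac12\Tr(\xi\,\Delta\sin\Delta)\ \ge\ \tfrac14\Tr(\xi\Delta^2).
\end{align*}
The last step uses $\|\Delta\|\le1$ and $v\sin v\ge v^2/2$ on $[-1,1]$. This proves the first claim.

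Write $K_t=BH+Z_t$. Each sign is drawn after its label, so Lemma~\ref{lem:matrix}(a) gives
\begin{equation}\label{eq:Z}
\E\,\lmax(Z_t)\le\sqrt{2Ns}\qquad(t\le N).
\end{equation}
Thus $\mathcal E_N\le B+\sqrt{2Ns}$, while $\mathcal E_0\ge0$. Summing the first claim over $t$ gives
\[
D\le\frac{4(B+\sqrt{2Ns}+1)}N\le\frac{36}\delta\sqrt{\frac sN}\le\frac{\nu^2}{64}.\qedhere
\]
\end{proof}

\mypar{Undisturbed answers come from one state} Let $(x_1,y_1),(x_2,y_2),\dots$ be the outputs of the runs of $\Sample(K)$ that follow the $t^*$ training rounds. With $\theta=\frac12\sqrt{s/L}$, define recursively
\[
\sigma_j\propto\exp\Big(\theta\sum_{l<j}c_lO_{x_l}\Big),\qquad
p_j=\Tr(\sigma_jO_{x_j}),\qquad c_j=y_j-\sin p_j .
\]
The surrogate state is $\sigma_R=\sigma_{j^*+1}$. It is determined by $R$.

Fix $R$. Let $\chi_R$ be the state of $\regS$ after preparation. For $1\le i\le q$, let $\varphi_i$ be the joint state of the workspace and $\regS$ just after $V_i$ in the real execution. Put
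\[
J=\sum_x\proj x\otimes\big(\tO_x-\Tr(\sigma_RO_x)I\big),
\]
and define the errors
\[
\eta_0=\Tr\Big(\chi_R\big(\tO_\star-\Tr(\sigma_RH)I\big)^2\Big),\qquad
\eta_i=\Tr(\varphi_iJ^2)\quad(1\le i\le q).
\]

\begin{lemma}\label{lem:learn}
$\sum_{i=0}^q\E\sqrt{\eta_i}\le\delta/2$.
\end{lemma}

\begin{proof}
Consider the process that performs $t^*$ training rounds and then all $L$ runs of $\Sample(K)$. Let $\chi_j^-$ and $\chi_j$ be the states of $\regS$ just before and just after the weak measurement in run $j$. Each is conditioned on the record at that moment. Define
\[
W_j=\E\Tr\big(\chi_j^-(\tO_{x_j}-p_jI)^2\big).
\]
Lemma~\ref{lem:matrix}(b), applied to the state $\avg_K(\chi_L)$, gives for every record
\begin{equation}\label{eq:regret}
\sum_{j=1}^Lc_j\big(\Tr(\chi_L\tO_{x_j})-p_j\big)\le4\sqrt{sL}.
\end{equation}
We bound the expectation of the $j$th term from below, in two steps.

First condition on the record up to and including $y_j$. This fixes $x_j$, $p_j$ and $c_j$. Let $\xi_j$ be $\chi_j$ together with fresh ancillas. Let $U_j$ perform the remaining $L-j$ runs coherently, and put $\Delta_j=U_j^\dagger\tO_{x_j}U_j-\tO_{x_j}$. The conditional expectation of $\Tr(\chi_L\tO_{x_j})$ is $\Tr(\chi_j\tO_{x_j})+\Tr(\xi_j\Delta_j)$. Put $d_j=\E\Tr(\xi_j\Delta_j^2)$. Since $|c_j|\le2$, Cauchy--Schwarz gives
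\[
\E\big[c_j(\Tr(\chi_L\tO_{x_j})-p_j)\big]\ \ge\ \E\big[c_j(\Tr(\chi_j\tO_{x_j})-p_j)\big]-2\sqrt{d_j}.
\]

Now condition only on the record up to $x_j$. This fixes $p=p_j$ and $A=\tO_{x_j}$. By~\eqref{eq:weak}, the conditional expectation of $c_j(\Tr(\chi_jA)-p)$ is
\begin{align*}
\sum_y(y-\sin p)\Tr\big(\chi_j^-M_y(A-pI)M_y\big)
&=\Tr\big(\chi_j^-(\sin A-(\sin p)I)(A-pI)\big)\\
&\ge\tfrac12\Tr\big(\chi_j^-(A-pI)^2\big),
\end{align*}
because $p$ and the spectrum of $A$ lie in $[0,1]$. So the $j$th term of~\eqref{eq:regret} has expectation at least $W_j/2-2\sqrt{d_j}$.

For uniform $j$, the pair $(\xi_j,\Delta_j)$ is distributed exactly as the pair $(\xi,\Delta)$ of training round $t^*+1$. As $t^*$ is uniform, $\frac1L\sum_jd_j=D$. Concavity of the square root and Lemma~\ref{lem:energy} now give
\[
\frac1L\sum_jW_j\le8\sqrt{s/L}+4\sqrt D\le\nu .
\]
Finally, run $j^*+1$ starts from $\chi_R$. If it chooses $i\ge1$, it prepares $\varphi_i$ and measures $\regX$, and $J$ is block diagonal with respect to that measurement. If it chooses $i=0$, it uses the label $\star$ on $\chi_R$. Hence
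\[
\frac1{q+1}\sum_{i=0}^q\E\,\eta_i=\frac1L\sum_jW_j\le\nu .
\]
By concavity again, $\sum_i\E\sqrt{\eta_i}\le(q+1)\sqrt\nu=\delta/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Fix $R$ and purify $\chi_R$, so that each $\varphi_i$ is a vector. The generators of $\Gamma_K$ and $E_{\sigma_R}$ commute, so $E_{\sigma_R}^\dagger\Gamma_K=\Rot(J)$. Therefore
\[
\|(\Gamma_K-E_{\sigma_R})\varphi_i\|\le\tfrac12\|J\varphi_i\|=\tfrac12\sqrt{\eta_i}.
\]
Replace the gates $\Gamma_K$ by $E_{\sigma_R}$ one at a time, starting from the last, as in~\cite{BBBV97}. The final vector moves by at most $\frac12\sum_{i=1}^{q-1}\sqrt{\eta_i}$. This bounds the statistical distance between the real and ideal distributions of $w$.

In the real execution, $(w,1)$ has probability $\Tr(\varphi_q(\proj w\otimes\tO_{x}))$, where $x$ is the label in $w$. Suppose we instead set $o=1$ with probability $\Tr(\sigma_RO_x)$. The distribution then changes by
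\[
\sum_w\big|\Tr(\varphi_q\proj wJ)\big|\le\Tr(\varphi_q|J|)\le\sqrt{\eta_q}.
\]
Lemma~\ref{lem:learn} now gives (i).

Let $\chi$ be the state of $\regS$ given $R$, either at the end of preparation or just before release. At most $qL$ gates $\Gamma_K$ have been applied since training ended. They change the expectation of $K$ by at most $1/N$. By Lemma~\ref{lem:energy} and $t^*\le N-1$, we get $\E\Tr(\chi K)\ge B\Tr(\rho H)-1$. Moreover,
\[
B\Tr(\avg_K(\chi)H)=\Tr(\chi K)-\Tr(\avg_K(\chi)Z_{t^*})\ge\Tr(\chi K)-\lmax(Z_{t^*}).
\]
With~\eqref{eq:Z} this yields
\[
\E\Tr(\avg_K(\chi)H)\ge\Tr(\rho H)-\frac{1+\sqrt{2Ns}}B\ge\Tr(\rho H)-\frac\delta2 .
\]
Taking $\chi$ just before release proves the claim about $\rho_{\rm out}$. For $\chi=\chi_R$ we have
\[
|\Tr(\avg_K(\chi_R)H)-\Tr(\sigma_RH)|\le\sqrt{\eta_0},
\]
so Lemma~\ref{lem:learn} proves the claim about $\sigma_R$. The running time is treated in Appendix~\ref{apx:eff}.
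\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Let $\eps$ be a small constant multiple of $\delta$. Let {\sf Est} weakly measure $H$ often enough to estimate any eigenvalue within $\eps$, except with probability $\eps^2$. Its Kraus operators are functions of $H$. So repeated runs have the same statistics as if $H$ had been measured first.

The simulator runs {\sf Est} and records the estimate $\hat v$. Then $\hat v\succeq_\eps\Val(\rho)$. Let $H'$ be the test that runs {\sf Est} again and accepts if the result is at least $\hat v-2\eps$. The current state passes $H'$ with average probability at least $1-2\eps^2$. If $\Pi$ projects onto the eigenspaces of $H$ with eigenvalue at least $\hat v-3\eps$, then $H'\le\Pi+\eps^2I$.

Now run the simulator of Proposition~\ref{prop:mean} with the test $H'$ and accuracy $\eps^2$. This gives (i). Let $\chi$ be either $\sigma_R$ or the released state given $\hat v$. Then $\E\Tr(\chi H')\ge1-3\eps^2$, and hence
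\[
\E\Tr(\chi(I-\Pi))\le4\eps^2 .
\]
So measuring $H$ on the released state gives at least $\hat v-3\eps$, except with probability $4\eps^2$. By Markov's inequality, $\Tr(\sigma_R\Pi)\ge1-\eps$ except with probability $4\eps$, and in that case $\Tr(\sigma_RH)\ge\hat v-4\eps$. Chaining with $\hat v\succeq_\eps\Val(\rho)$ proves (ii) and (iii) with error $5\eps$. Implementing {\sf Est} by a circuit with error $\eps^2$ changes only the constants.
\end{proof}

\subsection{Lifting Reductions for Sparse Games}

\begin{theorem}[Quantum lifting for sparse games]\label{thm:sparse}
Let $\red=(\extg,T,\intg)$ be a $\beta$-effective black-box reduction, classical or quantum. If $\intg$ is sparse, then $\red$ has a durable one-copy lifting.
\end{theorem}

We use the tests labelled by partial transcripts. The test $(a_{\le i},b_{\le i})$ feeds $a_1,\dots,a_i$ to the circuits of $\qadv$ and accepts if the replies are $b_1,\dots,b_i$. The next lemma builds a rewindable classical adversary from the expectation oracle for these tests.

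\begin{lemma}\label{lem:classical}
Under the hypotheses of Theorem~\ref{thm:sparse}, let $\eps$ be an inverse polynomial. There is a polynomial-time quantum oracle machine $T'$ such that, for all large $n$ and every state $\sigma$,
\[
\omega_{\extg}\big(T'^{\,E_\sigma}\big)\ge\beta(\Tr(\sigma H)-\eps)-\eps .
\]
\end{lemma}

\begin{proof}
Let $\intg$ be $k$-sparse and put $\gamma=\eps/(4mk)$. Write $P(a_{\le i},b_{\le i})$ for the probability that $\sigma$ passes the corresponding test, with $P=1$ for $i=0$. Summing $P(a_{\le i},b_{\le i})$ over $b_i$ gives $P(a_{<i},b_{<i})$.

\emph{A smoothed strategy.} Consider the classical strategy that answers $b_i$ with conditional probability
\[
\frac{P(a_{\le i},b_{\le i})+\gamma}{P(a_{<i},b_{<i})+2\gamma}.
\]
Fix a transcript and write $P_i=P(a_{\le i},b_{\le i})$. Let $Q_i$ be the probability that the smoothed strategy answers $b_{\le i}$ to $a_{\le i}$. We claim that $Q_i\ge P_i-2i\gamma$. This holds for $i=0$. The ratio above is at most $1$, so by induction
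\[
Q_i\ge\big(P_{i-1}+2\gamma-2i\gamma\big)\frac{P_i+\gamma}{P_{i-1}+2\gamma}\ge P_i-2i\gamma .
\]
Sum the case $i=m$ over ${\rm Win}(r)$ and average over $r$. The smoothed strategy has value at least $\Tr(\sigma H)-2m\gamma k=\Tr(\sigma H)-\eps/2$. This is the only use of sparsity.

\emph{Fixing the randomness.} A \emph{node} is a tuple $z=(u,i,a_{\le i},b_{<i})$ with $u\in\{0,1\}^n$. Let $\pi(z)$ be the smoothed probability of answering $1$ at $z$. Let $\Theta$ be a random function from nodes to $\{0,2^{-n},\dots,1-2^{-n}\}$. Define $F_\Theta(u,a)$ bit by bit, answering $1$ at $z$ exactly when $\Theta(z)<\pi(z)$.

The values of the $2^n$ strategies $F_\Theta(u,\cdot)$ are independent. Each has mean at least $\Tr(\sigma H)-\eps/2-m2^{-n}$. By Hoeffding's inequality, for large $n$ we have $\omega_{\intg}(F_\Theta)\ge\Tr(\sigma H)-\eps$ except with probability $\eps/2$. Hence
\begin{equation}\label{eq:exact}
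\E_\Theta\,\omega_{\extg}(T^{F_\Theta})\ge\beta(\Tr(\sigma H)-\eps)-\eps/2 .
\end{equation}

\emph{Evaluating $F_\Theta$.} Let $\zeta$ be an inverse polynomial to be chosen. We have $\pi=(P^{(1)}+\gamma)/(P^{(0)}+P^{(1)}+2\gamma)$, where $P^{(0)}$ and $P^{(1)}$ belong to the two extensions of the node. For nonnegative arguments, both partial derivatives are at most $1/(2\gamma)$ in absolute value. So polynomially many calls to $E_\sigma$ estimate $\pi(z)$ within $\zeta$, except with probability $\zeta/m$.

Call $z$ \emph{marked} if $|\Theta(z)-\pi(z)|\le\zeta$. Call an input $(u,a)$ \emph{bad} if the path that $F_\Theta$ follows on it contains a marked node. On any other input, using the estimates in place of $\pi$ gives $F_\Theta(u,a)$ with probability at least $1-\zeta$.

To answer a query, $T'$ runs this procedure coherently on fresh ancillas, adds the result into the answer register, and uncomputes. This operation is block diagonal in $(u,a)$. On a query state with squared amplitude $\mu$ on bad inputs, its result is therefore within $2\sqrt\zeta+2\sqrt\mu$ of the result of an exact query.

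Let $T$ make $q_T$ queries, and consider one of them in the execution with the exact oracle $F_\Theta$. An unbounded algorithm that knows $\sigma$ can run this execution up to that query, measure the input, and search its path for a marked node. This takes at most $2mq_T$ queries to $\Theta$. Each node is marked with probability at most $2\zeta+2^{-n}\le3\zeta$. By Fact~\ref{fact:ro}(b), $\E_\Theta\,\mu\le3\zeta(4mq_T+1)^2$.

Replace the exact queries by approximate ones, starting from the last. The average success probability changes by at most
\[
2q_T\big(\sqrt\zeta+(4mq_T+1)\sqrt{3\zeta}\big),
\]
which is at most $\eps/2$ for a suitable inverse polynomial $\zeta$. The resulting machine makes polynomially many queries to $\Theta$. By Fact~\ref{fact:ro}(a), it can draw $\Theta$ from an efficient family of polynomial independence. Together with~\eqref{eq:exact} this proves the lemma.
\end{proof}

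\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Take $T'$ from Lemma~\ref{lem:classical} with $\eps=\delta/3$. Let $\expt$ be the interaction between $T'$ and the external challenger, with all measurements deferred. The verdict is a function of $w$, and the final test is not used.

The machine $\hat T$ runs the preparation phase of Theorem~\ref{thm:sim} for $\expt$ with accuracy $\eps$. It then runs $T'$ against the real challenger and lets the simulator serve the oracle calls. This is possible because the query registers belong to $T'$. The resulting interaction is a real execution of $\expt$. By (i), Lemma~\ref{lem:classical} and (ii),
\[
\omega_{\extg}(\hat T(\qadv))\ge\E\,\beta(\Tr(\sigma_RH)-\eps)-2\eps\ge\E\,\beta(\Val(\rho)-2\eps)-3\eps .
\]
Finally $\hat T$ returns the released register, and (iii) gives durability.
\end{proof}

\subsection{Lifting Probing Reductions}\label{sec:probe}

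In this subsection $\intg$ need not be sparse. We assume that $T$ and the external challenger, including its verdict, are classical and polynomial-time.

\begin{definition}[Probing reductions]
A \emph{probe} is a polynomial-size classical interactive circuit chosen by $T$. It interacts with a fresh execution of the adversary, which has fresh hidden coins, and returns one bit to $T$. A reduction is \emph{probing} if it makes polynomially many adaptively chosen probes and then runs the adversary once more, with fresh hidden coins and without rewinding. In this last run $T$ sees all messages. Both phases may be interleaved with the external game.
\end{definition}

For a probing reduction, $\beta$-effective means effective on all randomized classical strategies, efficient or not. Without probes these are the straight-line reductions. Probes let a reduction estimate the adversary's success on distributions of its choice, which may depend on the external challenge, before deciding how to embed that challenge.

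\begin{theorem}[Quantum lifting for probing reductions]\label{thm:probe}
Every $\beta$-effective probing reduction has a one-copy lifting.
\end{theorem}

\begin{proof}
For a state $\sigma$, let $\mathcal A_\sigma$ be the classical strategy that draws each reply from its conditional distribution under $\qadv$ with advice $\sigma$. The two behave identically in any single classical interaction. So $\mathcal A_\sigma$ has value $\Tr(\sigma H)$, and with it $T$ succeeds with probability at least $\beta(\Tr(\sigma H))$.

Each probe $x$, run against the circuits of $\qadv$, is a test $O_x$. Against $\mathcal A_\sigma$ it returns $1$ with probability $\Tr(\sigma O_x)$. Let $T'$ estimate this probability using $E_\sigma$ and toss a coin with the estimated bias. With polynomially many calls, the total statistical error is at most $\eps=\delta/3$.

After the last probe, let $x$ be the joint classical configuration of $T$ and the challenger. Finishing the game from $x$ with the circuits of $\qadv$ and computing the verdict is also a test. Let $\expt$ run $T'$ and the challenger to this point and place this label in $\regX$. Its ideal execution with $\sigma$ has $o=1$ with probability at least $\beta(\Tr(\sigma H))-\eps$.

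The machine $\hat T$ prepares the simulator for $\expt$ with accuracy $\eps$ and plays the probing phase as $T'$. It then releases $\regS$ and finishes the game by running $\qadv$ on that register. It never needs to know the final label, since it carries out the final test jointly with the real challenger. The verdict is distributed as the bit $o$ of the real execution. By (i) and (ii), it is {\sf succ} with probability at least $\E\,\beta(\Val(\rho)-\eps)-3\eps$.
\end{proof}

\section{Applications}

To apply Theorem~\ref{thm:sparse}, one counts the winning answers in the internal game. The steps of the black-box proof need not be inspected. Throughout this section $\eps$ is an inverse polynomial.

\subsection{Pseudorandom Generators from One-Way Functions}

The analysis of XMSS in~\cite{Son14} passes through the generator of H{\aa}stad, Impagliazzo, Levin and Luby, and a footnote there asks for a formal lifting of its proof. Without the one-copy requirement this follows from~\cite{BM25}. We obtain a constructive and durable version.

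The classical result is as follows~\cite{HILL99,VZ12}. For each polynomial-time function $f$ there is a polynomial-time stretching generator $g$. For each $\eps$ there are a polynomial $p$ and a polynomial-time oracle machine that inverts $f$ with probability at least $1/p$, given any oracle that wins the distinguishing game for $g$ with probability at least $1/2+\eps/4$.

\begin{proposition}
Suppose $\qadv$ wins the distinguishing game for $g$ with probability at least $1/2+\eps$. Then one copy of its advice suffices to invert $f$ in quantum polynomial time, durably, with probability at least $\eps/(4p)$.
\end{proposition}

\begin{proof}
The game is $1$-sparse. Apply Theorem~\ref{thm:sparse} with $\delta\le\eps/(4p)$, where $\beta$ is $1/p$ from $1/2+\eps/4$ onwards and $0$ below. By~\eqref{eq:markov}, the success probability is at least $\eps/(2p)-\delta$.
\end{proof}

\subsection{Concurrent Attacks from One Copy}

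\begin{proposition}
Suppose $\qadv$ wins a sparse game with probability $\omega$, and let $t$ be a polynomial. With one copy of its advice, a polynomial-time machine wins all of $t$ independent sessions, interleaved in any fixed order, with probability at least $\omega^t-\eps$.
\end{proposition}

\begin{proof}
Running a classical adversary with an independent tape in each session is a black-box reduction with $\beta(v)=v^t$. This function is convex and $t$-Lipschitz on $[0,1]$. Apply Theorem~\ref{thm:sparse} with $\delta=\eps/(t+1)$.
\end{proof}

For example, a state that lets an attacker recover one random plaintext with probability close to $1$ lets it recover many. This holds even if the attacker cannot check its answers.

\subsection{Worst-Case Lattice Problems}

Regev's reduction~\cite{Reg09} is adaptive and calls its oracle in superposition. Fix a prime modulus $p\le{\rm poly}(n)$, a noise rate $\alpha\in(0,1)$ with $\alpha p>2\sqrt n$, and a polynomial number of samples. Take any oracle that wins the decision-LWE game with probability at least $1/2+\eps/4$. With this oracle, the reduction solves the shortest independent vectors problem (SIVP) within a factor $\tilde O(n/\alpha)$ on any $n$-dimensional lattice. It runs in quantum polynomial time and succeeds with probability at least $2/3$.

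\begin{proposition}
Suppose $\qadv$ wins this decision-LWE game with probability at least $1/2+\eps$. Given one copy of its advice and any $n$-dimensional lattice, a quantum polynomial-time algorithm solves SIVP within $\tilde O(n/\alpha)$, durably, with probability at least $\eps/4$.
\end{proposition}

\begin{proof}
Let the external challenger send the given lattice and judge the answer. Its verdict need not be efficient. The construction in Theorem~\ref{thm:sparse} is uniform in the challenger's circuit, so it is a single algorithm that takes the lattice as input. By~\eqref{eq:markov} it succeeds with probability at least $\eps/3-\delta$, and we take $\delta\le\eps/12$.
\end{proof}

\section{Discussions}

For sparse games, one copy of quantum advice serves a black-box reduction as well as a classical adversary does, up to an inverse-polynomial error. Some restriction on the game is necessary, given the counterexamples of~\cite{BBK22,LMQW22}. We do not claim that sparsity is the exact boundary. In particular, it would be useful to cover games whose winning answers are only computationally unique, as in collapsing protocols.

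Two further questions concern the simulator. Its running time is a large polynomial in $s$, $q$ and $1/\delta$, and we do not know the best dependence on any of them. It also rehearses the particular experiment that it will serve. We do not know whether a single preparation phase can serve all efficient experiments.

\appendix

\section{Proof of Lemma~\ref{lem:matrix}}\label{apx:matrix}

Both parts use the Golden--Thompson inequality, $\Tr e^{A+A'}\le\Tr(e^Ae^{A'})$ for Hermitian $A,A'$.

(a) Let $Z_t=\sum_{j\le t}e_jO_j$ with $t\ge1$, and let $\lambda>0$. Averaging over the last sign,
\[
\E_{e_t}\Tr e^{\lambda Z_t}\le\Tr\big(e^{\lambda Z_{t-1}}\cosh(\lambda O_t)\big)\le e^{\lambda^2/2}\Tr e^{\lambda Z_{t-1}} .
\]
So $\E\,e^{\lambda\lmax(Z_t)}\le2^se^{t\lambda^2/2}$. Jensen's inequality gives $\E\,\lmax(Z_t)\le s/\lambda+t\lambda/2$. Take $\lambda=\sqrt{2s/t}$.

(b) Let $\Phi_j=\Tr\exp(\theta\sum_{l<j}c_lO_l)$, so that $\Phi_1=2^s$. We have $|\theta c_j|\le1$, and $e^v\le1+v+v^2$ on $[-1,1]$. Hence
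\[
\Phi_{j+1}\le\Phi_j\Tr(\sigma_je^{\theta c_jO_j})\le\Phi_j\exp\big(\theta c_j\Tr(\sigma_jO_j)+4\theta^2\big).
\]
Also $\ln\Phi_{L+1}\ge\theta\lmax(\sum_jc_jO_j)\ge\theta\sum_jc_j\Tr(\chi O_j)$. The sum in the lemma is therefore at most $s/\theta+4\theta L=4\sqrt{sL}$. \qed

\section{Details on the Running Time}\label{apx:eff}

Here ``polynomial'' refers to the sizes of the given circuits and to $1/\delta$. Call a Hermitian operator $A$ of polynomial norm \emph{simulable} if $e^{-iAt}$ can be implemented within diamond distance $\zeta$, in time that is also polynomial in $|t|$ and $1/\zeta$. We use three observations.

\begin{enumerate}
\item \emph{Tests are simulable.} Let $C$ be the unitary circuit for the family, controlled on the label, and let $\Pi$ project onto acceptance. Let $P$ be the identity or $Y$ on a target qubit, possibly tensored with a projector on a control qubit. We can evolve directly under $C^\dagger\Pi C\otimes P$. Its compression to ancillas in state $|0\rangle$ is $A=\sum_x\proj x\otimes O_x\otimes P$. Evolving for a short time $h$ with fresh ancillas and discarding them gives the channel $\varphi\mapsto\varphi-ih[A,\varphi]+O(h^2)$, where the error is in diamond norm. So $O(1+|t|+t^2/\zeta)$ such steps implement $e^{-iAt}$.
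\item A sum of polynomially many simulable operators, with polynomially bounded real coefficients, is simulable by the product formula~\cite{Llo96}.
\item Suppose $A$ is simulable, and $V$ and $V^\dagger$ can be implemented to any inverse-polynomial error in polynomial time. Then $V^\dagger AV$ is simulable.
\end{enumerate}

By the first two observations each $K_t$ is simulable, and $\|K_t\|\le B+N$. Replacing the integrals that define $\avg_K$ and $\tO_x$ by averages over $M$ equally spaced times causes an error $O(\tau\|K\|/M)$. Thus $\avg_K$ can be implemented, and $\sum_x\proj x\otimes\tO_x\otimes Y$ is simulable. This implements $\Gamma_K$, its inverse, and their controlled versions.

The unitary $U$ of a training round is a polynomial-size circuit of these gates and of gates outside $\regS$. Hence $\Delta\otimes Y=U^\dagger(\tO_x\otimes Y)U-\tO_x\otimes Y$ is simulable. Every $K_t$ is an explicit combination of the \emph{original} tests. The nesting $K\to\Gamma_K\to U\to\Delta$ therefore has constant depth, independent of $t$, and the total cost is polynomial.

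To finish the proof of Proposition~\ref{prop:mean}, take the exact construction with accuracy $\delta/2$ and implement it with total error $\delta/4$ in trace distance. Keep the same map $R\mapsto\sigma_R$. Claim (i) compares the joint distributions of $R$ with the real output and with the ideal output, and each of these moves by at most $\delta/4$. The two expectations in the proposition also move by at most $\delta/4$. All three claims therefore hold with accuracy $\delta$. \qed

\end{document}
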